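\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rk}{\mathbb R^k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zk}{\mathbb Z^k}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\A}{(\mathcal A)}
\DeclareMathOperator{\ent}{ent}

\begin{document}

\title[Rigidity of measurable time changes]
{Rigidity of measurable time changes for algebraic actions of higher rank abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study measurable orbit preserving maps between split diagonalizable actions of $\Rk$ and $\Zk$, $k\ge2$, on quotients of semisimple Lie groups by irreducible lattices. We prove that if the cocycle of such a map is asymptotically linear, then the map is an affine covering followed by a measurable displacement along orbits. Consequently, Kakutani equivalence and integrable orbit equivalence of these actions imply algebraic isomorphism.
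\end{abstract}

\maketitle

\section{Introduction}

We ask how much of an algebraic action of a higher rank abelian group can be recovered from its measurable orbit structure. Two rigidity phenomena bear on this question. First, a measurable isomorphism between two such actions is affine. This was proved by Katok, Katok and Schmidt for toral automorphisms \cite{KKS}, and by Kalinin and Spatzier for nilmanifolds and compact quotients of semisimple groups \cite{KaS}. Einsiedler and Lindenstrauss later classified all joinings on arithmetic quotients of perfect groups \cite{EL}. Second, Katok and Spatzier showed that H\"older time changes of the standard Anosov actions are trivial \cite{KS1}. The results of the first kind allow an irregular map but no time change. The second allows a time change but needs regularity.

If both are allowed at once, some restriction is necessary. All free ergodic $\Zk$-actions are orbit equivalent \cite{OW2}, and for $k\ge2$ all free ergodic $\Rk$-actions are orbit equivalent by maps which are smooth on orbits \cite{Ru}. The classical restriction is that the time change be linear on large scales. It leads to Kakutani equivalence, developed in higher rank in \cite{Ka,FN,dJR}. For unipotent flows, rigidity under time changes goes back to Ratner \cite{Ra}. Lindenstrauss and Wei \cite{LW} proved that Kakutani equivalences between unipotent flows on semisimple quotients are algebraic unless the flows are loosely Kronecker. Kanigowski, Kunde, Vinhage and Wei \cite[Section 1.2]{KKVW} recently raised the corresponding problem for higher rank hyperbolic actions, asking whether the isomorphism rigidity of \cite{KKS} survives under Kakutani equivalence.

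In this paper we solve this problem in the semisimple case. We consider any subgroup of dimension at least two of a split Cartan subgroup, acting on the quotient by any irreducible lattice. We show that every Kakutani equivalence between two such actions is an affine isomorphism, up to a displacement along orbits. In particular, the Kakutani class determines the group, the lattice and the acting subgroup. Our main theorem does not require the map to be invertible, and it also applies to $\Zk$-actions. For these it shows that integrable orbit equivalence implies algebraic isomorphism. Belinskaya's theorem \cite{B}, that integrably orbit equivalent transformations are conjugate up to reversing time, fails for general $\Zk$-actions \cite{FF}. Thus its analogue is restored within our class. Our method does not cover toral automorphisms, for which the question remains open.

Section 2 fixes the setting and records the results we use. The theorems on $\Rk$-actions are stated in Section 3, and those on $\Zk$-actions in Section 4. Sections 5--7 contain the proof. Measure rigidity does not apply at the outset, since the graph of an orbit preserving map is not invariant under the diagonal action. What survives is a counting statement: at scale $e^{-n}$ the map respects Bowen balls on each of $e^{o(n)}$ pieces of the space. We combine this with the idea of \cite{KS2,KaS} of moving along a Lyapunov hyperplane, where the dynamics is isometric on the orbits of the centralizer. Long returns produce many pairs of holonomies, one in each space, which the map approximately intertwines. As in Gowers' treatment of approximate homomorphisms \cite{Go}, the Balog--Szemer\'edi--Gowers theorem turns these pairs into an approximate group. The product theorem of He and de Saxc\'e \cite{HS} places this group near the graph of a true homomorphism. (Approximate homomorphisms of Lie groups are studied for a different purpose in \cite{GMM}.) Comparing consecutive scales, we obtain an exact ``derivative'' of the map at almost every point. Its size solves the cohomological equation for the time change, after which \cite{EL} applies.

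\section{Preliminaries and Notations.}

\subsection{Algebraic Actions.}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Let $\Gamma\subset G$ be an irreducible lattice, not necessarily uniform, and let $\mu$ be the Haar probability measure on $X=G/\Gamma$. Let $\rho$ be an embedding of $\Rk$ into a split Cartan subgroup of $G$. We call $(X,\mu,\rho)$ a {\em split algebraic action}. We write $tx=\rho(t)x$ and $t^{-1}S=\{x:tx\in S\}$. The action is essentially free, and every $t\ne0$ is mixing by the Howe--Moore theorem. A second action of this kind will be denoted by $(X',\mu',\rho')$, with $X'=G'/\Gamma'$.

We regard $G$ as a group of linear maps of its Lie algebra $\fg$. Inversion on $G$ is then the restriction of a linear map, namely transposition with respect to the Killing form. For $g\in G$ and $w\in\fg$ put $g^t=\rho(t)g\rho(-t)$ and $w^t=\mathrm{Ad}(\rho(t))w$. We have $\fg=\bigoplus\fg_\lambda$, where the {\em weights} $\lambda$ are linear functionals on $\Rk$ and $w^t=e^{\lambda(t)}w$ on $\fg_\lambda$. The weights span the dual of $\Rk$. We fix a Euclidean norm for which the $\fg_\lambda$ are orthogonal, and use the operator norm for matrices. The entropy of $t$ is
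\[
\ent(t)=\sum_{\lambda(t)>0}\lambda(t)\dim\fg_\lambda=\ent(-t).
\]
The number of elements of $\Gamma$ of norm at most $r$ grows at most polynomially in $r$. We also note that
\begin{equation}\label{log}
|(\log g)^t|\le C\|g^t\|^{\dim G}\qquad\text{if }\|g-1\|\le 1/4 .
\end{equation}
Indeed, $g^t$ has the same spectrum as $g$. So we can write its logarithm as a Cauchy integral over the circle $|z-1|=1/2$ and bound the resolvent by Cramer's rule.

\subsection{Orbit Maps and Time Changes.}\label{orbitmaps}
Let $X_0\subset X$ have positive measure. A measurable map $\phi:X_0\to X'$ is an {\em orbit map} if $\phi_*(\mu|_{X_0})\ll\mu'$ and there is a measurable function $\tau$ with values in $\Rk$ such that, almost everywhere,
\[
\phi(tx)=\tau(t,x)\,\phi(x)\qquad\text{for }t\in\Zk\text{ and }x,tx\in X_0 .
\]
This includes nonsingular orbit preserving maps for the $\Rk$-actions, as well as those for their restrictions to $\Zk$. By freeness $\tau$ is a cocycle. We discard null sets so that all sets and maps are Borel and these identities hold everywhere.

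An orbit map is {\em asymptotically linear} with matrix $M\in GL(k,\R)$ if the following holds. For every $e\in\Zk$ and $\epsilon>0$ there are a set $F\subset X_0$ with $\mu(X_0\setminus F)<\epsilon$ and a constant $C_F$ such that
\begin{equation}\label{AL}
|\tau(je,x)-jMe|\le\epsilon|j|+C_F\qquad\text{whenever }j\in\Z\text{ and }x,(je)x\in F.
\end{equation}
If $X_0=X$ and each $\tau(t,\cdot)$ is integrable, the theorems of Birkhoff and Egorov give \eqref{AL} with $Mt=\int\tau(t,x)\,d\mu$. In that case only the invertibility of $M$ has to be checked.

A {\em Kakutani equivalence} of the $\Rk$-actions is an isomorphism of one action with a tempered time change of the other \cite{FN,KKVW}. Thus it is a measure class preserving isomorphism $\phi:X\to X'$ which takes orbits onto orbits, and for which the maps $\tau(\cdot,x):\Rk\to\Rk$ are uniformly bi-Lipschitz. Since $\tau(jt,x)/j\to Mt$ for each $t\in\Rk$, the matrix $M$ is invertible, and $\phi$ is asymptotically linear.

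For $\Zk$-actions, a {\em stable orbit equivalence} is an injective orbit map such that two points of $X_0$ lie on the same $\Zk$-orbit if and only if their images do. The Kakutani equivalences of \cite{dJR} are stable orbit equivalences which satisfy a version of \eqref{AL} that is uniform over all directions. In particular they are asymptotically linear.

\subsection{Results Used in the Proof.}
A split algebraic action is exponentially mixing; see \cite[Theorem 1.12 and Corollary 3.5]{KM2}, and \cite{KeS} for the spectral gap in the uniform case. That is, there are $c>0$ and $l$ such that for smooth functions supported in a given compact set,
\begin{equation}\label{mix}
\Big|\int f_0(x)f_1(tx)\,d\mu-\int f_0\,d\mu\int f_1\,d\mu\Big|\le Ce^{-c|t|}\|f_0\|_{C^l}\|f_1\|_{C^l}.
\end{equation}

Let $H$ be the connected adjoint group of a semisimple Lie algebra, with Haar measure $m$. Denote by $\mathcal P(H)$ the finite dimensional space of functions on $H$ which are affine in the matrix entries, with any norm. By analyticity \cite[Proposition 3.4]{KM1}, for every compact $\Omega\subset H$ there are $c_0,C>0$ such that
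\begin{equation}\label{remez}
m\{h\in\Omega:|f(h)|\le r\|f\|\}\le Cr^{c_0}\qquad(0\ne f\in\mathcal P(H),\ r>0).
\end{equation}
The same then holds for vector valued maps with components in $\mathcal P(H)$.

In the next two theorems $\mathsf G$ is a connected Lie group with a left invariant Riemannian metric, and $N(B,\delta)$ is the least number of $\delta$-balls covering $B$.

\begin{theorem}[{Tao \cite[Theorem 6.10]{T}}]\label{BSG}
For every compact $\Omega\subset\mathsf G$ there is $C$ with the following property. Let $K\ge2$, $0<\delta<1$ and $B\subset\Omega$, and suppose that
\[
N\big(\{(b_1,b_2,b_3,b_4):b_i\in B,\ \mathrm{dist}(b_1^{-1}b_2,b_3^{-1}b_4)\le\delta\},\delta\big)\ge N(B,\delta)^3/K .
\]
Then there are $B_1\subset B$ and $g\in B_1$ such that $B_2=B_1g^{-1}$ satisfies
\[
N(B_2,\delta)\ge K^{-C}N(B,\delta),\qquad N(B_2B_2B_2,\delta)\le K^CN(B,\delta).
\]
\end{theorem}

In \cite{T} the set $B_1$ is obtained inside a right translate of an approximate group $\Lambda$ whose covering number is comparable to that of $B$. The form above follows because $B_2\subset\Lambda\Lambda$.

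\begin{theorem}[{He--de Saxc\'e \cite[Theorem 1.2]{HS}}]\label{product}
Let $\mathsf G$ be perfect. There is a neighborhood $U$ of the identity such that for every $\kappa>0$ there is $\epsilon>0$ for which the following holds when $\delta$ is small. Suppose that $B\subset U$ satisfies
\begin{enumerate}
\item $N(B,\delta)\le\delta^{-\dim\mathsf G+\kappa}$;
\item the image of $B$ modulo any proper closed connected normal subgroup has $r$-covering number at least $\delta^\epsilon r^{-\kappa}$ for all $r\ge\delta$;
\item $B$ is not contained in the $\delta^\epsilon$-neighborhood of a proper closed connected subgroup.
\end{enumerate}
Then $N(BBB,\delta)\ge\delta^{-\epsilon}N(B,\delta)$.
\end{theorem}

\begin{theorem}[{Einsiedler--Lindenstrauss \cite[Theorem 1.4]{EL}}]\label{joinings}
Let $k\ge2$. Every ergodic joining of the restrictions to $\Zk$ of two split algebraic actions gives full measure to one orbit of its stabilizer in $G\times G'$.
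\end{theorem}

The theorem in \cite{EL} concerns arithmetic quotients of $\Q$-almost simple groups on which the group generated by unipotents is ergodic. By Margulis' arithmeticity theorem \cite{M}, $X$ and $X'$ are quotients of such spaces by compact factors of the ambient groups. To obtain our statement, lift the joining with Haar measure on the compact fibers, take an ergodic component, and project it back.

\section{Main Results.}

Throughout this section and the next, $(X,\mu,\rho)$ and $(X',\mu',\rho')$ are split algebraic actions of $\Rk$ with $k\ge2$.

\subsection{Rigidity of Orbit Maps}

\begin{theorem}\label{main}
Let $\phi:X_0\to X'$ be an asymptotically linear orbit map with matrix $M$. Then there are an isomorphism $\psi:G\to G'$, an element $g_0\in G'$ and a measurable function $b:X_0\to\Rk$ such that:
\begin{enumerate}
\item $\psi\circ\rho=\rho'\circ M$.
\item $\psi(\Gamma)\subset g_0\Gamma'g_0^{-1}$, so that $\Psi(g\Gamma)=\psi(g)g_0\Gamma'$ is a finite affine covering $X\to X'$.
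\item For almost every $x\in X_0$ we have $\phi(x)=b(x)\Psi(x)$. Hence
\[
\tau(t,x)=Mt+b(tx)-b(x).
\]
\end{enumerate}
\end{theorem}

The proof occupies Sections \ref{proofmain}--\ref{proofsym}.
\smallskip

\noindent{\bf Remark 1}. No regularity of $\phi$ or $\tau$ is assumed. If $\phi$ happens to be invertible, nothing is assumed about its inverse.
\smallskip

\noindent{\bf Remark 2}. The geodesic flows of all closed hyperbolic surfaces are isomorphic \cite{OW1}, so the theorem fails for $k=1$. Products of these flows show that it fails for reducible lattices. By \cite{Ru} it fails without a growth condition on $\tau$, even for maps which are smooth on orbits.

\subsection{Kakutani Rigidity and Rigidity of Time Changes}

\begin{theorem}\label{kak}
Every Kakutani equivalence between the two $\Rk$-actions has the form $\phi(x)=b(x)\Psi(x)$, where $b$ is measurable and $\Psi$ is an affine isomorphism which intertwines the actions up to an automorphism of $\Rk$.
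\end{theorem}

\begin{proof}
In view of Theorem \ref{main}, it suffices to show that the covering $\Psi$ is injective on a set of full measure. Let $x,z$ be typical points with $\Psi(x)=\Psi(z)$. Then $\phi(x)$ and $\phi(z)$ lie on one orbit, so $z=tx$ for some $t\in\Rk$. Thus $Mt$ fixes $\Psi(x)$, and $t=0$.
\end{proof}

\begin{corollary}
The two actions are Kakutani equivalent if and only if some isomorphism $G\to G'$ takes $\rho(\Rk)$ onto $\rho'(\Rk)$ and $\Gamma$ onto a conjugate of $\Gamma'$. Actions of full split Cartan subgroups are Kakutani equivalent if and only if $\Gamma$ and $\Gamma'$ are isomorphic groups.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{kak}. The second follows from the first, the strong rigidity of lattices \cite{M}, and the conjugacy of split Cartan subgroups.
\end{proof}

For example, subgroups $\Gamma\subset SL(3,\Z)$ of different finite indices give inequivalent actions of the positive diagonal group on $SL(3,\R)/\Gamma$, although all these actions have the same Lyapunov exponents.

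\begin{corollary}
Let $\beta$ and $\beta'$ be tempered time changes of the two actions. Define their cocycles by $tx=\beta(\kappa(t,x))x$ and $ty=\beta'(\kappa'(t,y))y$. If $\beta$ and $\beta'$ are measurably isomorphic, then there are $M\in GL(k,\R)$ and an affine isomorphism $\Psi$ with $\Psi(tx)=(Mt)\Psi(x)$ such that $\kappa(t,x)$ is measurably cohomologous to $\kappa'(Mt,\Psi x)$.
\end{corollary}

\begin{proof}
The isomorphism $\phi$ is a Kakutani equivalence of the original actions. By Theorem \ref{kak}, $\phi(x)=\beta'(b_1(x))\Psi(x)$ for a measurable $b_1$. Computing $\phi(tx)$ in two ways gives $\kappa(t,x)+b_1(x)=b_1(tx)+\kappa'(Mt,\Psi x)$.
\end{proof}

\section{$\Zk$ Actions and Integrable Orbit Equivalence.}

We now restrict both actions to $\Zk$.

\begin{theorem}\label{kakZ}
Let $\phi$ be an asymptotically linear stable orbit equivalence between the two $\Zk$-actions, for instance a Kakutani equivalence. Then $M\in GL(k,\Z)$ and $\phi(x)=b(x)\Psi(x)$, where $b$ takes values in $\Zk$ and $\Psi$ is an affine isomorphism with $\Psi(tx)=(Mt)\Psi(x)$.
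\end{theorem}

\begin{proof}
Apply Theorem \ref{main}. Since $\tau$ takes values in $\Zk$, we have $b(tx)=b(x)-Mt$ modulo $\Zk$. This relation extends $b$ modulo $\Zk$ from $X_0$ to $X$, and its coordinates define eigenfunctions. By mixing, $M$ is an integer matrix and $b$ is constant modulo $\Zk$. We absorb the constant into $\Psi$.

Now, on a set of full measure, two points lie on the same $\Zk$-orbit whenever their images under $\Psi$ do. As in Theorem \ref{kak}, this shows that $\Psi$ is injective. Applied to $x$ and $(M^{-1}s)x$ with $s\in\Zk$, it shows that $M^{-1}s\in\Zk$.
\end{proof}

\begin{corollary}
Let $\phi:X\to X'$ be an orbit equivalence of the $\Zk$-actions such that $\tau(t,\cdot)$ is integrable for every $t$. Then the conclusions of Theorem \ref{kakZ} hold. In particular, the actions are algebraically isomorphic up to an automorphism of $\Zk$.
\end{corollary}

\begin{proof}
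We must show that $Mt=\int\tau(t,x)\,d\mu$ is invertible. The mean ergodic theorem in the coordinate directions gives $\|\tau(t,\cdot)-Mt\|_{L^1}=o(|t|)$. So for large $r$ there is $x$ such that $|\tau(t,x)-Mt|=o(r)$ for at least half of the $t\in\Zk$ with $|t|\le r$. If $M$ were singular, these values of $\tau(t,x)$ would lie in a set of $o(r^k)$ integer points. This is impossible because $t\mapsto\tau(t,x)$ is injective.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{Scheme of the Proof}
Replacing $\rho'$ by $\rho'\circ M$ and $\tau$ by $M^{-1}\tau$, we assume that $M$ is the identity. Fix a nonzero weight $\chi$ of $\rho'$. Our main task is to show that $\chi\circ\tau$ is cohomologous to a linear functional.

In Section \ref{coords} we introduce a function $\xi$ which records the position of $\phi(x)$ along the centralizer of $\ker\chi$. In Section \ref{bowen} we show that $\phi$ respects Bowen balls on large pieces of $X$. In Section \ref{derivative} we formulate an approximation property $\A$ of $\xi$ and use it to construct a derivative. In Section \ref{straight} we solve the cohomological equation and finish the proof. Property $\A$ itself is established in Sections \ref{proofA} and \ref{proofsym}.

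We use a parameter $\eta>0$, always assumed sufficiently small, and an integer $n\to\infty$. Put
\[
\delta=e^{-n},\qquad K=e^{\eta n}.
\]
Constants $c,C,\theta$ are positive and {\em do not depend on $\eta$ or $n$}. We write $P\lesssim Q$ if $P\le K^CQ$ for all large $n$; how large $n$ must be may depend on $\eta$. Thus a factor hidden by $\lesssim$ is negligible compared with any fixed power of $1/\delta$.

\subsection{Coordinates and holonomies}\label{coords}
Since $k\ge2$, we can choose $a\ne0$ in $\ker\chi$ such that $|\lambda(a)|\ge1$ for every weight $\lambda$ of $\rho$ or $\rho'$ which is not a multiple of $\chi$. Put
\[
\fl=\bigoplus_{\lambda(a)=0}\fg_\lambda,\qquad\fn=\bigoplus_{\lambda(a)\ne0}\fg_\lambda .
\]
The algebra $\fl$ is reductive and contains $\log\rho(\Rk)$. Write $\fl=\fh\oplus\fc$, where $\fh=[\fl,\fl]$ and $\fc$ is the center. Define $\fl'$ and $\fn'$ in the same way. This time write $\fl'=\fh'\oplus\fc'$, where $\fh'$ is a {\em simple} ideal on which $\rho'$ acts nontrivially and $\fc'$ is the complementary ideal. Subscripts denote components in these decompositions.

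Let $H$ and $H'$ be the connected adjoint groups of $\fh$ and $\fh'$. For now $H$ is allowed to be trivial. The connected subgroups with Lie algebras $\fl$ and $\fl'$ map onto $H$ and $H'$ by homomorphisms $\pi$ and $\pi'$. Put $d(t)=\pi(\rho(t))$ and $d'(t)=\pi'(\rho'(t))$. Let $\zeta\in\fh'$ be a unit vector which is the $\fh'$-component of an element of $\log\rho'(\Rk)$. Then $\zeta$ is fixed by $\pi'(\exp\fg'_0)$, and in particular by every $d'(t)$.

Choose $(x_*,x'_*)$ in the support of $(\mathrm{id}\times\phi)_*(\mu|_{X_0})$. After conjugating the lattices, we may assume that they are the stabilizers of these points. For a sufficiently small $r_0$ put
\[
O_j=\{gx_*:\|g-1\|<jr_0\},\qquad O=O_3 .
\]
Each $x\in O$ is $\bar xx_*$ for a unique $\bar x$ near the identity, and
\[
\bar x=\exp(w_1)\exp(w_2)\exp(w_3),\qquad w_1\in\fh,\ w_2\in\fc,\ w_3\in\fn .
\]
Put $p(x)=\pi(\exp w_1)\in H$ and $g(z,x)=\bar z\bar x^{-1}$. A {\em plaque} is a subset of $O$ on which $w_2$ and $w_3$ are fixed. We transfer the Haar measure $m$ of $H$ to each plaque by $p$. On $O$, the measure $\mu$ is comparable to the product of $m$ with Lebesgue measure on the set of plaques. For $x,z\in O$ and $w=\log g(z,x)$ we have
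\begin{equation}\label{pz}
\|p(z)-\pi(\exp w_\fl)\,p(x)\|\le C|w_\fn| ,
\end{equation}
and $x,z$ lie on one plaque exactly when $w\in\fh$. For $x\in O\cap t^{-1}O$ define the cocycles
\[
\gamma(t,x)=(\overline{tx})^{-1}\rho(t)\bar x\in\Gamma,\qquad\sigma(t,x)=p(tx)^{-1}d(t)p(x)\in H .
\]

We make the same constructions on $X'$ and use the same letters $p,g,\gamma,\sigma$ for them. Call an element of $\fg$, $\fg'$ or $\Rk$ {\em small} if its norm is below a fixed constant, chosen so that the corresponding translations take $O_1$ into $O_2$ and $O_2$ into $O_3$ in both spaces. The following lemma holds in both spaces.

\begin{lemma}\label{basic}
Let $t\in\Rk$.
\begin{enumerate}
\item Suppose that $\gamma(t,z)=\gamma(t,x)$, and let $w=\log g(z,x)$. Then $g(tz,tx)=g(z,x)^t$, this element has norm at most $2$, and
\[
\|\sigma(t,z)-\sigma(t,x)\|\le C\|d(t)\|\,(|w_\fn|+|w^t_\fn|).
\]
If $x,z$ lie on one plaque, then so do $tx,tz$, and $\sigma(t,z)=\sigma(t,x)$.
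\item Let $x,tx\in O_2$. If $w$ and $w^t$ are small, then $\gamma(t,\exp(w)x)=\gamma(t,x)$. A small change of $t$ changes neither $\gamma(t,x)$ nor $\sigma(t,x)$.
\item Each level set of $\gamma(t,\cdot)$ has measure at most $Ce^{-\ent(t)}$. On $O_2\cap t^{-1}O_2$ this function takes at most $Ce^{\ent(t)}$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity in (1) follows from the definition of $\gamma$, and it gives $\log g(tz,tx)=w^t$. Now apply \eqref{pz} at $x$ and at $tx$, and use $\pi(\exp w_\fl^t)=d(t)\pi(\exp w_\fl)d(t)^{-1}$. Part (2) follows from the injectivity of the chart and \eqref{pz}. For fixed $r$, the set of $w$ with $|w|,|w^t|\le r$ has volume comparable to $e^{-\ent(t)}$. Hence (1) bounds the measure of each level set from above, and (2) bounds from below the measure of each level set meeting $O_2\cap t^{-1}O_2$. This proves (3).
\end{proof}

Choose $E_0\subset X_0\cap O_1\cap\phi^{-1}(O'_1)$ of positive measure such that
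\begin{equation}\label{ac}
\phi_*(\mu|_{E_0})\le C\mu' .
\end{equation}
For points of $E_0$, primes denote the objects pulled back from $X'$:
\begin{gather*}
p'(x)=p(\phi x),\qquad g'(z,x)=g(\phi z,\phi x),\\
\gamma'(t,x)=\gamma(\tau(t,x),\phi x),\qquad\sigma'(t,x)=\sigma(\tau(t,x),\phi x).
\end{gather*}
The function we will study is
\[
\xi(x)=p'(x)^{-1}\zeta\in\fh' .
\]
It does not change when $\phi(x)$ is moved slightly along its orbit. For $t\in\Zk$ and $x,tx\in E_0$ we have
\begin{equation}\label{equiv}
p(tx)=d(t)\,p(x)\,\sigma(t,x)^{-1},\qquad\xi(tx)=\sigma'(t,x)\,\xi(x).
\end{equation}

\subsection{Bowen balls}\label{bowen}

\begin{lemma}\label{coding}
For every $\eta>0$ there is a set $E\subset E_0$ of positive measure with the following property. For each large $n$ it can be partitioned into $\lesssim1$ Borel sets, called {\em pieces}, so that for $x,z$ in one piece, $g=g(z,x)$ and $g'=g'(z,x)$ are within $1/K$ of the identity and
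\[
|s|\le n/\eta,\quad\|g^s\|\le2\qquad\Longrightarrow\qquad\|(g')^s\|\le K\qquad(s\in\Rk).
\]
\end{lemma}

\begin{proof}
Put $N=n/\eta$ and take $\epsilon$ much smaller than $\eta^2$. Choose a finite set $\mathcal E\subset\Zk\setminus\{0\}$ whose directions are $\epsilon^3$-dense in the unit sphere. Choose $F\subset E_0$ of positive measure on which \eqref{AL} holds for all $e\in\mathcal E$.

Fix $e\in\mathcal E$ and let $T=\rho(e)$. For $x\in F$ let $r(x)$ be the first return time to $F$ under $T$, and put
\[
\omega(x)=\big(r(x),\gamma'(r(x)e,x)\big).
\]
By \eqref{AL}, the norm of the second entry is at most exponential in $r(x)$. So there is $L$ such that $\omega$ takes at most $L^r$ values with first entry $r$. Let $\epsilon_1>0$ be very small. By the theorems of Kac and Lusin there is a compact $F_1\subset F$ on which $\omega$ is locally constant, with $\int_{F\setminus F_1}r\,d\mu<\epsilon_1$.

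The {\em label} of $x$ is the list of the pairs $(j,\omega(T^jx))$ for which $0\le j\le N$ and $T^jx\in F\setminus F_1$. By the theorems of Birkhoff and Egorov there is $E\subset F$ of positive measure such that, for all large $N$, all $x\in E$ and all $e\in\mathcal E$, the return times in the label add up to at most $2\epsilon_1N$. Such a label is determined by the left endpoints and the right endpoints of the disjoint intervals $[j,j+r(T^jx))$, together with one of at most $L^{2\epsilon_1N}$ choices of lattice elements. Each set of endpoints consists of at most $2\epsilon_1N$ integers in $[0,2N]$. Hence, for $\epsilon_1$ small enough, there are at most $e^{\epsilon N}\le K$ collections of labels for all $e\in\mathcal E$ together. Partition $E$ according to these collections, and subdivide so that $g$ and $g'$ are within $1/K$ of the identity. This gives $\lesssim1$ pieces.

Let $x,z$ lie in one piece, and suppose that $0<|s|\le N$ and $\|g^s\|\le2$. Take $e\in\mathcal E$ whose direction is within $\epsilon^3$ of that of $s$, and put $j_1=\lfloor(1-\epsilon)|s|/|e|\rfloor$. In a basis of weight vectors, the modulus of each entry of $g^{us}-1$ is the weighted geometric mean of its values at $u=0$ and $u=1$. For $0\le u\le1-\epsilon$ it is therefore at most $3e^{-\epsilon^2N}$. For $0\le j\le j_1$ the vector $je$ is within $\epsilon^3N$ of such a $us$. So $\|g^{je}-1\|\le Ce^{(C\epsilon^3-\epsilon^2)N}$, and the distance between $T^jx$ and $T^jz$ tends to zero uniformly.

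By induction, $x$ and $z$ have the same return times $j\le j_1$ to $F$, and $\omega(T^jx)=\omega(T^jz)$ at these times. Indeed, at a common return time either $j$ occurs in the common label, or both points lie in $F_1$ and are very close. Let $j$ be the last of these times. Then $\gamma'(je,x)=\gamma'(je,z)$, that is,
\[
\rho'(\tau(je,z))\,g'\,\rho'(-\tau(je,x))=g'(T^jz,T^jx).
\]
The right side is bounded. Moreover $r(T^jx)\le\max(2\epsilon_1N,\max_{F_1}r)$, so $|je-s|\le3\epsilon N$ for small $\epsilon_1$ and large $N$. By \eqref{AL}, both values of $\tau$ are within $5\epsilon N$ of $s$. Hence $\|(g')^s\|\le e^{C\epsilon N}\le K$.
\end{proof}

The lemma remains true when $E$ is replaced by a subset of positive measure.

\begin{lemma}\label{holder}
There is $\theta\in(0,1]$ such that the following holds for $x,z$ in one piece, with $w=\log g(z,x)$.
\begin{enumerate}
\item If $r\ge\delta$, $|w_\fn|\le r$ and $\|p(z)-p(x)\|\le r$, then $|\xi(z)-\xi(x)|\lesssim r^\theta$.
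\item Suppose that $x,z$ lie on one plaque, $tx,tz\in E_0$, and $\gamma'(t,x)=\gamma'(t,z)$. If $\tau(t,z)-\tau(t,x)$ is small and $|\tau(t,x)|\le n/\sqrt\eta$, then $\|\sigma'(t,z)-\sigma'(t,x)\|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=g(z,x)$ and $w'=\log g'(z,x)$.

(1) We may assume that $r$ is below a fixed constant. By \eqref{pz} we have $|w_\fh|\le Cr$, so $|w-w_\fc|\le Cr$. Since $\rho$ fixes $w_\fc$, we get $\|g^s\|\le2$ for all $|s|\le c\log(1/r)$. Lemma \ref{coding} and \eqref{log} then give $|w'_\lambda|\lesssim r^\theta$ for every weight $\lambda\ne0$. As $\pi'(\exp\fg'_0)$ fixes $\zeta$, the claim follows from \eqref{pz} on $X'$.

(2) Here $g$ commutes with $\rho(\R a)$. Applying Lemma \ref{coding} and \eqref{log} with $s=\pm na/(\eta|a|)$, we get $|w'_{\fn'}|\lesssim e^{-n/(\eta|a|)}$. Now apply Lemma \ref{basic}(1),(2) to $\phi x$ and $\phi z$ at the time $\tau(t,x)$. It bounds the difference by $Ce^{Cn/\sqrt\eta}|w'_{\fn'}|$, which is at most $\delta$ for small $\eta$.
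\end{proof}

\subsection{The derivative}\label{derivative}
Let $V=\mathcal P(H)\otimes\fh'$. This is a finite dimensional space of maps $H\to\fh'$. It is invariant under left and right translations by $H$ and under the action of $H'$ on values. From now on, $\ell$ denotes a linear functional of norm one on $\fh'$.

Given constants $c_1\in(0,1)$ and $C_1$, a {\em patch} of level $n$ is a pair $(D,v)$, where $v\in V$ and $D\subset E$ lies in one plaque and one piece, such that
\[
m(D)\ge K^{-C_1},\qquad|\xi-v\circ p|\le\delta^{c_1}\text{ on }D,\qquad\|\ell\circ v\|\ge K^{-C_1}\text{ for all }\ell .
\]
We say that $\xi$ has {\em property $\A$} if the following holds for every Borel set $F\subset E$. For almost every $x\in F$ and all large $n$, there is a patch $(D,v)$ of level $n$ with $x\in D\subset F$.

\begin{proposition}\label{propA}
There are $c_1,C_1$ such that for every sufficiently small $\eta$, the set $E$ in Lemma \ref{coding} can be chosen so that $\xi$ has property $\A$.
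\end{proposition}

We assume this proposition for the rest of the section and fix a small $\eta$. Sets defined by the existence of suitable maps $v\in V$ are analytic, hence measurable, and $v$ can be selected measurably on them.

Say that $v\in V$ {\em fits} $x\in E$ at level $n$ if $x$ belongs to a subset of $E$, contained in one plaque and of measure at least $K^{-C_1}$, on which $|\xi-v\circ p|\le\delta^{c_1/2}$.

\begin{lemma}\label{unique}
For almost every $x\in E$ and all large $n$, any two maps, each of which fits $x$ at level $n$ or $n+1$, are at distance at most $3\delta^{c_1/8}$.
\end{lemma}

\begin{proof}
Put $r=\delta^{c_1/2}$ and $\alpha=K^{-2C_1}$. Fix a plaque, and let $D(v)$ be the set of its points in $E$ at which $|\xi-v\circ p|\le r$. Among the maps with $m(D(v))\ge\alpha$, choose a maximal $r^{1/2}$-separated family $\{v_i\}$. By \eqref{remez},
\[
m(D(v_i)\cap D(v_j))\le Cr^{c_0/2}=o(\alpha^2)\qquad(i\ne j).
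\]
The plaque has bounded measure, so inclusion--exclusion shows that the family has at most $C/\alpha$ members.

Let $Z$ be the union of the sets $\{|(v_i-v_j)\circ p|\le Cr^{1/2}\}$ over all pairs with $\|v_i-v_j\|\ge r^{1/4}$. By \eqref{remez}, $m(Z)\le C\alpha^{-2}r^{c_0/4}$, which decays exponentially in $n$. Suppose that $v$ and $\tilde v$ fit a point $x\notin Z$ as in the statement. Take $v_i$ and $v_j$ within $r^{1/2}$ of them. These two maps differ by at most $Cr^{1/2}$ at $p(x)$. Hence $\|v_i-v_j\|<r^{1/4}$ and $\|v-\tilde v\|\le3r^{1/4}$. The lemma follows from Fubini's theorem and the Borel--Cantelli lemma.
\end{proof}

By property $\A$ and Lemma \ref{unique}, for almost every $x\in E$ there is a unique $v_x\in V$ with the following property. Whenever $v_n$ fits $x$ at level $n$ for all large $n$, we have
\[
\|v_n-v_x\|\le C\delta^{c_1/8}\qquad\text{for all large }n.
\]
The map $x\mapsto v_x$ is measurable. Taking $v_n$ from patches, we get $\|\ell\circ v_x\|\ge K^{-C_1}-C\delta^{c_1/8}>0$ for every $\ell$. Thus {\em the values of $v_x$ span $\fh'$}. We define the derivative $\Phi_x\in V$ by
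\[
\Phi_x(h)=p'(x)\,v_x(h\,p(x)).
\]

\begin{lemma}\label{chain}
For $t\in\Zk$ and almost every $x\in E\cap t^{-1}E$,
\[
\Phi_{tx}(h)=d'(\tau(t,x))\,\Phi_x\big(d(t)^{-1}h\,d(t)\big).
\]
\end{lemma}

\begin{proof}
Split $E\cap t^{-1}E$ into countably many sets $F$ on which $\gamma(t,\cdot)$ and $\gamma'(t,\cdot)$ are constant and $\tau(t,\cdot)$ has small oscillation. For a typical $x\in F$ and large $n$, property $\A$ gives patches $(D_n,v_n)$ with $x\in D_n\subset F$. By Lemma \ref{basic}(1) and \eqref{equiv}, the set $tD_n$ lies on the plaque of $tx$ and has the same measure as $D_n$. On $D_n$ the function $\sigma(t,\cdot)$ is constant, and by Lemma \ref{holder}(2) the function $\sigma'(t,\cdot)$ is constant up to $\delta$. So \eqref{equiv} shows that for large $n$ the map
\[
u\mapsto\sigma'(t,x)\,v_n\big(d(t)^{-1}u\,\sigma(t,x)\big)
\]
fits $tx$ at level $n$. In the limit, $v_{tx}(u)=\sigma'(t,x)v_x(d(t)^{-1}u\sigma(t,x))$. Substituting $u=h\,p(tx)$ and the definitions of $\sigma$ and $\sigma'$ gives the lemma.
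\end{proof}

\subsection{Removing the time change}\label{straight}
The operators which send $v\in V$ to the map $h\mapsto d'(s)v(d(t)^{-1}hd(t))$ are simultaneously diagonalizable. Their eigenvalues are $e^{\lambda'(s)-\lambda(t)}$, where $\lambda$ is a linear functional and $\lambda'$ is a weight of $\rho'$ on $\fh'$. The values of $\Phi_x$ span $\fh'$, on which $\rho'$ acts nontrivially. So there is a joint eigenspace with $\lambda'\ne0$ in which $\Phi_x$ has a nonzero component for all $x$ in a set $E_*$ of positive measure. Let $\beta(x)$ be the logarithm of the norm of this component. By Lemma \ref{chain},
\[
\lambda'(\tau(t,x))=\lambda(t)+\beta(tx)-\beta(x)\qquad(x,tx\in E_*).
\]
Almost every $\Zk$-orbit meets $E_*$. By the cocycle identity, this equation therefore extends $\beta$ consistently to $X_0$, and it holds there. As $\lambda'$ is a nonzero multiple of $\chi$, the cocycle $\chi\circ\tau$ is cohomologous to a linear functional.

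Doing this for weights $\chi$ which form a basis, we obtain a measurable $b:X_0\to\Rk$ and a linear map $M_1$ with
\[
\tau(t,x)=M_1t+b(tx)-b(x).
\]
Comparing with \eqref{AL} along returns to a set where $b$ is bounded shows that $M_1$ is the identity. So the map $\Psi(x)=(-b(x))\phi(x)$ extends to a measurable $\Zk$-equivariant map $X\to X'$.

We claim that $\Psi_*\mu=\mu'$. Given a null set in $X'$, almost every $\Rk$-orbit spends zero time in it. Since $\phi_*(\mu|_{X_0})\ll\mu'$, the orbit of $\Psi(x)$ has this property for almost every $x$. Hence $\int_{[0,1]^k}\rho'(s)_*\Psi_*\mu\,ds$ is absolutely continuous. It is also invariant, so it equals $\mu'$. This writes the $\Zk$-ergodic measure $\mu'$ as an average of $\Zk$-invariant measures, and the claim follows.

The measure $(\mathrm{id}\times\Psi)_*\mu$ is therefore an ergodic joining. By Theorem \ref{joinings}, its stabilizer $J\subset G\times G'$ has an orbit of full measure. So $J$ projects onto both $G$ and $G'$. If $(1,g')\in J$, then $g'$ fixes almost every point of $X'$, and $g'=1$. Thus $J$ is the graph of a continuous surjective homomorphism $\psi:G\to G'$, and for each $g$ we have $\Psi(gx)=\psi(g)\Psi(x)$ almost everywhere. By Fubini's theorem there is $g_0$ such that $\Psi(g\Gamma)=\psi(g)g_0\Gamma'$ almost everywhere, and $\psi(\Gamma)\subset g_0\Gamma'g_0^{-1}$.

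Since $\psi(\Gamma)$ is discrete and $\Gamma$ is irreducible, $\psi$ is injective. Finally, $\psi\circ\rho=\rho'$ on $\Zk$. Both homomorphisms are diagonalizable with positive eigenvalues, so they agree on $\Rk$. This proves Theorem \ref{main}, subject to Proposition \ref{propA}.

\section{$\xi$ has property $\A$}\label{proofA}

We prove Proposition \ref{propA} in two steps. In the first we count the returns along $a$ which have a prescribed holonomy. In the second we use these returns to verify the hypotheses of the next proposition. It involves no dynamics and is proved in Section \ref{proofsym}.

\begin{proposition}\label{sym}
Let $\Omega\subset H$ be compact and let $\theta\in(0,1]$. There are $c,C>0$ such that the following holds for all small $\delta$ and all $K$ with $\log(1/\delta)\le K\le\delta^{-c}$. Let $I$ be a finite set with uniform probability measure $\nu$. For $i\in I$ let $\sigma_i\in H$ and $\sigma'_i\in H'$ have norm at most $K$, and let $D_i\subset\Omega$ satisfy $m(D_i)\ge1/K$. Let $f_0,f_1:H\to\fh'$. Assume that:
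\begin{enumerate}
\item[(a)] $|f_j(h)-f_j(\tilde h)|\le K\|h-\tilde h\|^\theta$ for $j=0,1$ and all $h,\tilde h\in H$.
\item[(b)] For $h\in D_i$ we have $1/K\le|f_0(h)|\le K$ and
\[
|f_1(h\sigma_i^{-1})-\sigma'_if_0(h)|\le K\delta^\theta .
\]
\item[(c)] For all $\delta$-balls $U\subset H$ and $U'\subset H'$ in the matrix norm,
\[
\nu\{i:\sigma_i\in U\}\le K\delta^{\dim H},\qquad\nu\{i:\sigma'_i\in U'\}\le K\delta^{\dim H'} .
\]
\end{enumerate}
Then there are $i\in I$ and $v\in V$ such that $\|\ell\circ v\|\ge K^{-C}$ for all $\ell$, and
\[
m\{h\in D_i:|f_0(h)-v(h)|\le\delta^c\}\ge K^{-C}.
\]
\end{proposition}

\subsection{\it Step 1}
Put $A=e^{n\ent(a)}$, and let $A'$ be the same quantity for $\rho'$. By a {\em box} we mean a product of balls in $\fh$, in $\fc$ and in the spaces $\fg_\lambda\subset\fn$. We require it to lie in a fixed coordinate neighborhood of $0$ and to have all radii at least $\exp(-n\max_\lambda|\lambda(a)|)$.

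For a box $Q$ and $x\in O$, the indicator of $\exp(Q)x$ is bounded by a smooth function with integral at most $C\operatorname{vol}Q$ and $C^l$-norm at most $e^{Cn}$. Hence, by \eqref{mix}, there is $R\ge1$ independent of $\eta$ such that
\begin{equation}\label{boxes}
\mu\big(\exp(Q_0)x_0\cap s^{-1}\exp(Q_1)x_1\big)\le C\operatorname{vol}Q_0\operatorname{vol}Q_1
\end{equation}
for all boxes $Q_0,Q_1$, all $x_0,x_1\in O$ and all $|s|\ge Rn|a|$. We fix $R$ so that this holds on $X'$ as well.

\begin{lemma}\label{count}
Let $|s-(R+2)na|\le\eta^2n$, and let the point $x_0$ and the set $Z$ lie in $O_2\cap s^{-1}O_2$. Suppose that $\sigma(s,Z)$ lies in a $\delta$-ball and that
\begin{equation}\label{thick}
\|g(z,x_0)^{\pm na}\|\lesssim1,\qquad\|g(sz,sx_0)^{\pm na}\|\lesssim1\qquad(z\in Z).
\end{equation}
Then $\gamma(s,\cdot)$ takes $\lesssim A^R\delta^{\dim H}$ values on $Z$. The same holds on $X'$, with the bound $(A')^R\delta^{\dim H'}$.
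\end{lemma}

\begin{proof}
Let $Q$ be the set of $w\in\fg$ such that, for all weights $\lambda$,
\[
|w_\lambda|\le K^{-1}\min\big(e^{n\lambda(a)},e^{-(R+3)n\lambda(a)}\big).
\]
Its volume is $\gtrsim A^{-R-4}$. For $w\in Q$, the $\lambda$-components of both $w$ and $w^s$ are at most $K^{-1/2}e^{-n|\lambda(a)|}$. By Lemma \ref{basic}(2), $\gamma(s,\cdot)$ is constant on $\exp(Q)z$ for each $z\in Z$. So it suffices to show that $Z^+=\exp(Q)Z$ has measure $\lesssim A^{-4}\delta^{\dim H}$.

The points $y\in Z^+$ still satisfy \eqref{thick}. By \eqref{log}, the $\lambda$-components of $\log g(y,x_0)$ and $\log g(sy,sx_0)$ are therefore $\lesssim e^{-n|\lambda(a)|}$. Since $\|d(s)\|\lesssim1$, Lemma \ref{basic}(1) shows that $\sigma(s,Z^+)$ lies in a ball of radius $\lesssim\delta$.

Divide $Z^+$ into at most $C\delta^{-\dim H}$ parts, on each of which $p(y)$ lies in a $\delta$-ball. On such a part, $p(sy)=d(s)p(y)\sigma(s,y)^{-1}$ lies in a ball of radius $\lesssim\delta$. By \eqref{pz}, so do the $\fh$-components of the two logarithms. Each logarithm is thus confined to a box of volume $\lesssim A^{-2}\delta^{\dim H}$. By \eqref{boxes}, each part has measure $\lesssim A^{-4}\delta^{2\dim H}$, as required. The proof on $X'$ is identical.
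\end{proof}

\subsection{\it Step 2}
Choose $e\in\Zk$ whose direction is within $\eta^3$ of that of $a$. Shrink $E$ so that \eqref{AL} holds on $E$ for this $e$, with $\epsilon=\eta^3$. Put
\[
(q_0,\dots,q_5)=(-1,\ 0,\ 1,\ R+1,\ R+2,\ R+3).
\]
Let $E(n)$ be the set of $x\in E$ for which there are $t_0,\dots,t_5\in\Z e$, with $t_1=0$, such that
\[
t_jx\in E,\qquad|t_j-q_jna|\le\eta^2n,\qquad|\tau(t_j,x)-q_jna|\le\eta^2n .
\]
By the ergodic theorem, the gaps between returns to $E$ are sublinear. So almost every $x\in E$ belongs to $E(n)$ for all large $n$. We will prove the following statement.
\begin{quote}
$(*)$ For large $n$, every measurable $S\subset E(n)$ with $\mu(S)\ge1/K$ contains the set $D$ of some patch of level $n$.
\end{quote}
This implies property $\A$. Indeed, given $F\subset E$, the points of $F\cap E(n)$ which lie in no patch of level $n$ inside $F$ must form a set of measure less than $e^{-\eta n}$, and the Borel--Cantelli lemma applies.
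\smallskip

{\bf Names.} By the pigeonhole principle there is $S_1\subset S$ with $\mu(S_1)\gtrsim1$ on which the $t_j$ are constant, each $t_jS_1$ lies in one piece, and the functions $\tau(t_j,\cdot)$ and their differences have small oscillation. For $x\in S_1$ and $0\le j\le4$ put
\[
\gamma_j(x)=\gamma(t_{j+1}-t_j,t_jx),\qquad\gamma'_j(x)=\gamma'(t_{j+1}-t_j,t_jx).
\]
Suppose that $\gamma_j(z)=\gamma_j(x)$. Lemmas \ref{basic}(1) and \ref{coding} give $\|g'(t_jz,t_jx)^{t_{j+1}-t_j}\|\le K$. The corresponding increments of $\tau$ differ from $t_{j+1}-t_j$ by at most $4\eta^2n$, so $\|\gamma'_j(z)\gamma'_j(x)^{-1}\|\lesssim1$. Thus $\gamma'_j$ takes $\lesssim1$ values on each level set of $\gamma_j$. Keeping the most frequent value on each level set, successively for each $j$, we may assume that
\[
\gamma'_j\text{ is a function of }\gamma_j\text{ on }S_1,
\]
and that still $\mu(S_1)\gtrsim1$.

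We call $(\gamma_0(x),\dots,\gamma_4(x))$ the {\em name} of $x$. By Lemma \ref{basic}(3), the middle letter $\gamma_2$ takes $\lesssim A^R$ values and each other letter takes $\lesssim A$ values. The name determines $\gamma(t_5-t_0,t_0x)$, so it occurs on a set of measure $\lesssim A^{-R-4}$.

Call a name {\em typical} if it occurs on a subset of $S_1$ of measure at least $K^{-C}A^{-R-4}$, and its middle letter occurs on a subset of $S_1$ of measure at least $K^{-C}A^{-R}$. For large $C$, the typical names account for at least half of $\mu(S_1)$. So there are $\gtrsim A^{R+4}$ of them. We can therefore fix the four outer letters so that the set $I$ of middle letters which complete them to a typical name satisfies
\[
\#I\gtrsim A^R .
\]
For $i\in I$ let $W_i\subset S_1$ be the set of points with this name. Put $W=\bigcup W_i$ and $t=t_4$.
\smallskip

{\bf Plaques.} If $w\in\fh$ and $|w|\le1/K$, then all the $w^{t_j}$ are small. Let $W_i^+$ be the union of the sets $\exp(w)W_i$ over these $w$. Then $t_0W_i^+$ lies in one level set of $\gamma(t_5-t_0,\cdot)$, so $\mu(W_i^+)\lesssim A^{-R-4}\lesssim\mu(W_i)$. Every plaque which meets $W_i$ meets $W_i^+$ in measure $\gtrsim1$. By Fubini's theorem, some plaque meets $W_i$ in a set $\Delta_i$ with $m(\Delta_i)\gtrsim1$. Choose $x_i\in\Delta_i$ and put
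\[
D_i=p(\Delta_i),\qquad\sigma_i=\sigma(t,x_i),\qquad\sigma'_i=\sigma'(t,x_i).
\]
Both $\sigma_i$ and $\sigma'_i$ have norm $\lesssim1$, since $t$ and $\tau(t,x_i)$ are within $\eta^2n$ of $\R a$. The functions $\gamma(t,\cdot)=\gamma_3\gamma_2\gamma_1$ and $\gamma'(t,\cdot)=\gamma'_3\gamma'_2\gamma'_1$ are constant on $\Delta_i$. So Lemmas \ref{basic}(1) and \ref{holder}(2) give
\begin{equation}\label{const}
\sigma(t,x)=\sigma_i,\qquad\|\sigma'(t,x)-\sigma'_i\|\le\delta\qquad(x\in\Delta_i).
\end{equation}

{\bf Hypotheses (a) and (b).} Any two points $x,z\in W$ have the same outer letters. By Lemmas \ref{basic}(1) and \ref{coding},
\begin{equation}\label{four}
\|g^{\pm na}\|\lesssim1\quad\text{for each of }g=g(z,x),\ g(tz,tx),\ g'(z,x),\ g'(tz,tx).
\end{equation}
By \eqref{log}, the $\fn$-components of $\log g(z,x)$ and $\log g(tz,tx)$ are $\lesssim\delta$. Lemma \ref{holder}(1) now gives
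\[
|\xi(z)-\xi(x)|\lesssim\|p(z)-p(x)\|^\theta+\delta^\theta ,
\]
and the same inequality for $tz$ and $tx$. Define each coordinate of $f_0(h)$ as the infimum over $x\in W$ of that coordinate of $\xi(x)$ plus $K^C\|h-p(x)\|^\theta$. Define $f_1$ in the same way from the values $\xi(tx)$ at the points $d(t)^{-1}p(tx)$. Both maps are $\theta$-H\"older with constant $\lesssim1$. For large $C$ and all $x\in W$ they satisfy
\begin{equation}\label{ext}
|f_0(p(x))-\xi(x)|\lesssim\delta^\theta,\qquad|f_1(d(t)^{-1}p(tx))-\xi(tx)|\lesssim\delta^\theta .
\end{equation}
Note that $|\xi|$ is bounded above and below. So \eqref{equiv}, \eqref{const} and \eqref{ext} give (a) and (b), with a power of $K$ in place of $K$.
\smallskip

{\bf Hypothesis (c).} Fix $x_0\in W$. The elements $\gamma(t,x_i)$, $i\in I$, are distinct. By \eqref{four} and Lemma \ref{count}, the number of $i$ with $\sigma_i$ in a given $\delta$-ball is $\lesssim A^R\delta^{\dim H}$. This is the first half of (c).

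Now let $U'\subset H'$ be a $\delta$-ball and put $I'=\{i:\sigma'_i\in U'\}$. Apply Lemma \ref{count} on $X'$ to the set $\{\phi x_i:i\in I'\}$, the point $\phi x_0$ and the time $s=\tau(t,x_0)$. Its hypotheses hold by \eqref{four} and Lemma \ref{basic}(2). Since $\gamma'_1$ and $\gamma'_3$ are constant on $W$, the set $\mathcal B=\{\gamma'_2(x_i):i\in I'\}$ has $\lesssim(A')^R\delta^{\dim H'}$ elements.

Put $s_2=\tau(t_3-t_2,t_2x_0)$. The map $x\mapsto\phi(t_2x)$ takes each level set of $\gamma'_2$ in $S_1$ into a level set of $\gamma(s_2,\cdot)$ in $X'$, which has measure $\lesssim(A')^{-R}$. By \eqref{ac},
\[
\mu\{x\in S_1:\gamma'_2(x)\in\mathcal B\}\lesssim\delta^{\dim H'} .
\]
Since $\gamma'_2$ is a function of $\gamma_2$, this set contains the disjoint sets $\{x\in S_1:\gamma_2(x)=i\}$ for $i\in I'$. By typicality each of them has measure $\gtrsim A^{-R}$. Hence $\#I'\lesssim A^R\delta^{\dim H'}$, which is the second half of (c).
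\smallskip

For small $\eta$ we may now apply Proposition \ref{sym}, with a fixed power of $K$ in place of $K$. Together with \eqref{ext}, it gives a patch $(D,v)$ with $D\subset\Delta_i\subset S$, and with constants $c_1,C_1$ independent of $\eta$. This proves $(*)$ and Proposition \ref{propA}.

\section{Proof of Proposition \ref{sym}}\label{proofsym}

In this section $\lesssim$ hides bounded powers of the number $K$ in the proposition. By taking $c$ small, we make these negligible compared with each fixed power of $1/\delta$ that occurs. On compact sets, the matrix distance and the Riemannian distance are comparable. By {\em $r$-cells} we mean the members of a partition of a group into Borel sets of diameter at most $Cr$, each containing a ball of radius $r$.

\subsection{Non-concentration}
The elements of $H\times H'$ of norm at most $K$ are covered by $\lesssim1$ left translates of any fixed neighborhood of the identity. Pass to a subset of $I$ of proportion $\gtrsim1$ for which the elements $g_i=(\sigma_i,\sigma'_i)$ lie in one translate, say by $(\sigma_*,\sigma'_*)$. Replace $g_i$ by $(\sigma_*,\sigma'_*)^{-1}g_i$, and replace $f_1$ by $u\mapsto(\sigma'_*)^{-1}f_1(u\sigma_*^{-1})$. The hypotheses are preserved up to powers of $K$. So we may assume that all $g_i$ lie in a fixed compact set and that all $g_ig_j^{-1}$ lie in the neighborhood given by Theorem \ref{product} for $H\times H'$.

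Let $D$ be the union of those $\delta$-cells $Q\subset H$ for which
\begin{equation}\label{heavy}
\int m(D_i\cap Q)\,d\nu(i)\ge K^{-2}m(Q).
\end{equation}
The average of $m(D_i\setminus D)$ is at most $CK^{-2}$. So the set $I_1$ of indices with $m(D_i\cap D)\ge1/(2K)$ has $\nu(I_1)\ge1/2$. We claim that for all $\ell$ and all $r\ge\delta^\theta$,
\begin{equation}\label{nonconc}
m\{h\in D:|\ell(f_0(h))|\le r\}\lesssim r^{c_0}.
\end{equation}
By (a) and \eqref{heavy}, the left side is $\lesssim\int m\{h\in D_i:|\ell(f_0(h))|\lesssim r\}\,d\nu(i)$. Substitute $u=h\sigma_i^{-1}$. By (b), the pairs $(u,i)$ which occur have $u$ in a fixed compact set and satisfy
\[
1\lesssim|f_1(u)|\lesssim1,\qquad|\ell((\sigma'_i)^{-1}f_1(u))|\lesssim r .
\]
Fix such a $u$. The function $h'\mapsto\ell((h')^{-1}f_1(u))$ belongs to $\mathcal P(H')$. Its norm is $\gtrsim1$, because $H'$ acts irreducibly on $\fh'$. By \eqref{remez} and (c), the proportion of indices $i$ which occur with $u$ is $\lesssim r^{c_0}$. This proves \eqref{nonconc}. In particular, the hypotheses force $H$ to be nontrivial.

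\begin{lemma}\label{frame}
Let $f$ be $f_0$ or $f_1$, and let $(\alpha_j,\alpha'_j)$ be a finite family in a fixed compact subset of $H\times H'$. Suppose that for each $j$,
\[
|f(h\alpha_j^{-1})-\alpha'_jf_0(h)|\lesssim\delta^\theta
\]
for all $h$ in a set $P_j\subset D$ of measure $\gtrsim1$. Then on a subfamily of proportion $\gtrsim1$ we have
\[
\|\alpha'_j-\alpha'_l\|\lesssim\|\alpha_j-\alpha_l\|^\theta+\delta^\theta .
\]
\end{lemma}

\begin{proof}
By \eqref{nonconc} there is $r\gtrsim1$ such that, for every $j$ and every hyperplane in $\fh'$, the vector $f_0(h)$ is at distance at least $r$ from the hyperplane on at least half of $P_j$. Let $q=\dim\fh'$. Choosing points one after another, we see that the tuples $(h_1,\dots,h_q)\in P_j^q$ with
\[
|\det(f_0(h_1),\dots,f_0(h_q))|\ge r^q
\]
form a set of measure $\gtrsim1$. By Fubini's theorem, one tuple serves a proportion $\gtrsim1$ of the indices. For two such indices $j,l$, hypothesis (a) gives
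\[
|(\alpha'_j-\alpha'_l)f_0(h_s)|\lesssim\|\alpha_j-\alpha_l\|^\theta+\delta^\theta\qquad(1\le s\le q).
\]
Since $|f_0|\lesssim1$ on $D$, the lemma follows from Cramer's rule.
\end{proof}

\subsection{An approximate group}
Put $\delta_1=\delta^{\theta/2}$. Apply Lemma \ref{frame} to $f_1$ and the family $(g_i)_{i\in I_1}$. Sort the $\delta_1$-cells of $H\times H'$ dyadically by the $\nu$-mass which the resulting subfamily gives them. Cells of mass below a large power of $\delta$ can be ignored, which leaves $O(\log(1/\delta))$ classes. We obtain $I_2\subset I_1$ with $\nu(I_2)\gtrsim1$ and a number $\omega$ such that each cell receives from $I_2$ either no mass or a mass between $\omega$ and $2\omega$. The set $B=\{g_i:i\in I_2\}$ satisfies
\[
1/\omega\lesssim N(B,\delta_1)\lesssim1/\omega .
\]
By Lemma \ref{frame}, the part of $B$ above any $\delta_1$-ball in $H$ projects into a ball of radius $\lesssim\delta_1^\theta$ in $H'$. As $\dim H'\ge3$, this gives
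\begin{equation}\label{notfull}
N(B,\delta_1)\lesssim\delta_1^{-\dim(H\times H')+3\theta}.
\end{equation}

The sets $(D_i\cap D)\sigma_i^{-1}$, $i\in I_2$, lie in a fixed compact set and have measure $\gtrsim1$. By the Cauchy--Schwarz inequality, for a proportion $\gtrsim1$ of the pairs $(i,j)$ the two sets intersect in measure $\gtrsim1$. Let $u$ lie in this intersection. By (b), both $\sigma'_if_0(u\sigma_i)$ and $\sigma'_jf_0(u\sigma_j)$ are at distance $\lesssim\delta^\theta$ from $f_1(u)$. With $h=u\sigma_j\in D$, this reads
\[
\big|f_0\big(h(\sigma_i^{-1}\sigma_j)^{-1}\big)-(\sigma'_i)^{-1}\sigma'_jf_0(h)\big|\lesssim\delta^\theta .
\]
So Lemma \ref{frame} applies to $f_0$ and this family of elements $g_i^{-1}g_j$.

Sort the pairs in the resulting subfamily according to the $\delta$-cell containing $\sigma_i^{-1}\sigma_j$. There are at most $C\delta^{-\dim H}$ such cells. By the Cauchy--Schwarz inequality, a proportion $\gtrsim\delta^{\dim H}$ of the quadruples $(i,j,i',j')\in I_2^4$ consist of two pairs of the subfamily with the same cell. By Lemma \ref{frame}, these quadruples satisfy
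\[
\mathrm{dist}(g_i^{-1}g_j,\,g_{i'}^{-1}g_{j'})\le\delta_1 .
\]
By (c), a given triple $(i,j,i')$ is completed to such a quadruple by a proportion $\lesssim\delta^{\dim H}$ of the indices $j'$. Hence a proportion $\gtrsim1$ of the triples can be completed. These triples occupy $\gtrsim\omega^{-3}$ triples of $\delta_1$-cells.

Thus Theorem \ref{BSG} applies to $B$ at scale $\delta_1$. It gives $B_1\subset B$ and $B_2=B_1g^{-1}$ with
\begin{equation}\label{tripling}
N(B_2,\delta_1)\gtrsim1/\omega,\qquad N(B_2B_2B_2,\delta_1)\lesssim N(B_2,\delta_1).
\end{equation}
Let $I_3$ be the set of $i\in I_2$ for which the cell of $g_i$ meets $B_1$. Then $\nu(I_3)\gtrsim1$. So (c) implies:
\begin{quote}
$(**)$ The $C\delta_1$-neighborhoods of the projections of $B_2$ to $H$ and to $H'$ have Haar measure $\gtrsim1$.
\end{quote}

\subsection{The homomorphism}
Apply Theorem \ref{product} to $B_2$ at scale $\delta_1$, with $\kappa=\theta$. We may assume that $\epsilon\le1$. Condition (1) holds by \eqref{notfull}. By $(**)$, the image of $B_2$ in each simple factor of $H\times H'$ has $r$-covering number $\gtrsim r^{-3}$ for $\delta_1\le r\le1$. This gives condition (2). The conclusion of the theorem contradicts \eqref{tripling}, so condition (3) fails. Thus $B_2$ lies within $\delta_1^\epsilon$ of a proper closed connected subgroup $J\subset H\times H'$.

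We claim that the Lie algebra $\fj$ of $J$ projects onto $\fh$ and onto $\fh'$. Suppose that its projection $\fj_1$ to $\fh$ is proper. Then the projection of $J$ lies in the zero set of a nonzero function in $\mathcal P(H)$. If $\fj_1$ is not an ideal, use $h\mapsto\langle hw,u\rangle$ with suitable $w\in\fj_1$ and $u\perp\fj_1$. If it is an ideal, use $h\mapsto\langle hw-w,u\rangle$ with $w\ne0$ in the complementary ideal and a suitable $u$. By \eqref{remez}, the neighborhood in $(**)$ then has measure at most $C\delta_1^{\epsilon c_0}$, a contradiction. The same argument applies to $\fh'$.

It follows that $\fj\cap\fh'$ is an ideal of the simple algebra $\fh'$. It is zero, because $\fj$ is proper and projects onto $\fh$. So $\fj$ is the graph of a surjective homomorphism $\varphi:\fh\to\fh'$. Every $(h,h')\in J$ preserves this graph, which means that $h'\varphi=\varphi h$. Multiplying by a linear right inverse of $\varphi$, we see that $h'$ is a linear function of $h$ on $J$. The same is true on the coset $Jg$. Since inversion on $H'$ is linear, there is $\Lambda\in\mathcal P(H)\otimes\mathrm{End}(\fh')$ such that $(h')^{-1}=\Lambda(h)$ for all $(h,h')\in Jg$. Consequently,
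\[
\|(\sigma'_i)^{-1}-\Lambda(\sigma_i)\|\le C\delta_1^\epsilon(1+\|\Lambda\|)\qquad(i\in I_3).
\]
In particular $\|\Lambda(h)\|\le C(1+\delta_1^\epsilon\|\Lambda\|)$ on the $\delta$-neighborhood of $\{\sigma_i:i\in I_3\}$. By (c) this neighborhood has measure $\gtrsim1$. So \eqref{remez} gives $\|\Lambda\|\lesssim1+\delta_1^\epsilon\|\Lambda\|$. We conclude that
\begin{equation}\label{Lambda}
\|\Lambda\|\lesssim1,\qquad\|(\sigma'_i)^{-1}-\Lambda(\sigma_i)\|\lesssim\delta_1^\epsilon\qquad(i\in I_3).
\end{equation}

By Fubini's theorem there is $u\in H$ such that $u\sigma_i\in D_i\cap D$ for all $i$ in a set $I_4\subset I_3$ with $\nu(I_4)\gtrsim1$. Define $v\in V$ by
\[
v(h)=\Lambda(u^{-1}h)f_1(u).
\]
Then $\|v\|\lesssim1$. By (b) and \eqref{Lambda}, we have $|f_0-v|\lesssim\delta_1^\epsilon$ at the points $u\sigma_i$, $i\in I_4$. By (a), the same bound holds on the union $D_*\subset D$ of the $\delta$-cells containing these points. By (c), $m(D_*)\gtrsim1$.

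Now \eqref{heavy} gives an index $i$ with $m(D_i\cap D_*)\gtrsim1$. Moreover, by \eqref{nonconc}, for every $\ell$ there is $h\in D_*$ with $|\ell(f_0(h))|\gtrsim1$. Hence $\|\ell\circ v\|\gtrsim1$. This proves Proposition \ref{sym}, and with it Theorem \ref{main}. \qed

\end{document}
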